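# The Mitra–Nienhuis conjecture and sharp arm estimates for bond percolation on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mitra and Nienhuis conjectured that the number of loops surrounding a point in the dense O(1) model on a cylinder is governed by the characteristic polynomial of the Pascal matrix. We prove this for every circumference. We also prove the leading asymptotics conjectured by Mitra, with its Barnes-function amplitude, for every real loop weight $n\ge-1$. It follows that the one-arm and two-arm probabilities of critical bond percolation on $\mathbb Z^2$ are within constant factors of $r^{-5/48}$ and $r^{-1/4}$.

## 1. Results

Tile the cylinder $(\mathbb R/L\mathbb Z)\times\mathbb R$ by unit squares. In each tile, join the midpoints W, N, E, S of the sides by two disjoint arcs: either WN and SE (type A), or WS and NE (type B). The types are independent and equally likely. Let $N_L$ be the number of contractible loops surrounding the corner $o=(0,0)$. Put
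$$D(L,\theta)=e^{-i\theta L/2}\det_{0\le j,k<L}\left[\binom{j+k}{j}+e^{i\theta}\delta_{jk}\right].$$

**Theorem 1.** For all $L\ge1$, as an identity of entire functions of $\theta$,
$$\mathbb E\big[(2\cos\theta)^{N_L}\big]=\frac{D(L,\theta)}{D(L,\pi/3)}\times\begin{cases}1,&L\text{ even},\\[2pt] \dfrac{\sqrt3}{2\cos(\theta/2)},&L\text{ odd}.\end{cases}$$

It is known that $D(L,\pi/3)$ equals $A_{HT}(L)^2$ for even $L$ and $\sqrt3A_{HT}(L)^2$ for odd $L$, where $A_{HT}$ counts half-turn symmetric alternating sign matrices [CEKZ, MN2]. Theorem 1 is therefore exactly the conjecture of [MN1, MN2].

Let $G$ be the Barnes function. Set $\tau=\theta/2\pi$ and
$$\mathcal A(\tau)=\prod_{j=-1}^{1}G(1+\tau+j/3)\,G(1-\tau-j/3).$$

**Theorem 2.** Locally uniformly in the strip $|\operatorname{Re}\theta|<2\pi/3$, and also at $\theta=2\pi/3$,
$$\frac{D(L,\theta)}{D(L,\pi/3)}=\left(\frac{\mathcal A(\tau)}{\mathcal A(1/6)}+o(1)\right)L^{1/12-3\tau^2}\qquad(L\to\infty).$$

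For even $L$, and in the plane, the model is critical bond percolation. In each tile exactly one diagonal avoids the arcs. Call it open if it joins corners with even coordinate sum, and dual-open otherwise. A cluster on the cylinder *wraps* if it contains a noncontractible cycle.

In the plane, let $\Lambda_r=[-r,r]^2$, and let $\pi_1(r)$ be the probability of an open path from $o$ to $\partial\Lambda_r$. Let $\pi_2(r)$ be the probability that there is such a path and also a dual-open path from $o'=(1,0)$ to $\partial\Lambda_r$. We write $\asymp$ when a ratio is bounded above and below by positive constants.

**Theorem 3.** As $L\to\infty$ through even values,
$$\mathbb P(\text{the cluster of }o\text{ wraps})\sim\frac{\mathcal A(1/4)}{\mathcal A(1/6)}L^{-5/48},$$
$$\mathbb P(\text{the loop passing between }o,o'\text{ is noncontractible})\sim\frac{\mathcal A(1/3)}{\mathcal A(1/6)}L^{-1/4}.$$
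For critical bond percolation on the square lattice,
$$\pi_1(r)\asymp r^{-5/48},\qquad \pi_2(r)\asymp r^{-1/4},\qquad \mathbb P(o\leftrightarrow x)\asymp|x|^{-5/24}.$$

The two amplitudes are approximately $0.811$ and $0.594$.

### Previous results and what is new

Mitra and Nienhuis guessed Theorem 1 from exact data for small $L$. Mitra [M] guessed a full asymptotic expansion of $D(L,\theta)$ from Coulomb-gas predictions and numerics. Product formulas are known when $\theta$ is a multiple of $\pi/3$ [CEKZ]. These do not include the value $\theta=\pi/2$, which gives the wrapping probability. I know of no earlier proof of either conjecture. Theorem 2 proves Mitra's leading term in the stated range. It does not cover $2\pi/3<|\theta|<\pi$ or the lower-order terms.

The exponents $5/48$ and $1/4$ were proved for site percolation on the triangular lattice in [LSW, SW]. Sharp half-plane and polychromatic arm asymptotics on that lattice are in [DGLZ].

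For bond percolation on $\mathbb Z^2$, the best results I know are the following.

- The determination of the one-arm exponent is announced in [DKLM, §3.1].
- The preprint [O1] gives convergence to CLE$_6$, from which both exponents follow by the methods of [LSW, SW].
- Zhou [Z], building on Ikhlef and Ponsaing [IP], proved that the *half-plane* one-arm probability is $\asymp r^{-1/3}$.

Knowing an exponent gives an estimate $r^{-\alpha+o(1)}$. Theorem 3 removes the $o(1)$ for the whole-plane one-arm and two-arm events, and gives exact amplitudes on the cylinder. It uses no scaling limit and none of these three results.

### Method

We use the strategy that Cantini [C] applies to the rotor model, which goes back to Di Francesco and Zinn-Justin [DZ]. One introduces a spectral parameter for each column, normalises the stationary vector to be polynomial, and determines observables from exchange relations, size recursions and nested components. The degree bound is assumed in [C] for the rotor model. For our model we prove it.

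For our observable, the recursion leaves one constant undetermined at each size. We fix it by sending two spectral parameters to zero, and obtain a determinant. A complex shift of contour then reduces the asymptotics to a Szegő-type theorem, which we prove directly.

## 2. The polynomial stationary vector

The vector in this section was studied in [DZZ, KP]. We prove the properties we need. Put
$$\omega=e^{2\pi i/3},\qquad [x,y]=e^{i\pi/6}x+e^{-i\pi/6}y=e^{i\pi/6}(x-\omega y).$$

Label the points where the curves meet height zero by $1,\dots,L$, with $o$ between $L$ and $1$. A *pattern* records, up to isotopy, how they are paired in the lower half-cylinder. On the universal cover it is an $L$-periodic noncrossing family of arcs $(a,b)$ with $a<b<a+L$. For odd $L$, one point per period is unmatched and is enclosed by no arc. It is joined to infinity, and its winding is ignored.

Let $V_L$ be the vector space with the patterns as basis. The Temperley–Lieb operator $e_i$, with $i$ taken modulo $L$, joins the strands at $i,i+1$ and creates a new arc $(i,i+1)$. Closed loops, contractible or not, are erased with weight one. Let $\varphi_0,\varphi_1:V_{L-2}\to V_L$ insert the arcs $(0,1)$ and $(1,2)$ respectively. Let $\alpha_0$ be the pattern with arcs $(1-j,j)$ for $1\le j\le\lfloor L/2\rfloor$.

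Define
$$R_i(x)=a(x)+b(x)e_i,\qquad a(x)=\frac{x-\omega}{1-\omega x},\qquad b(x)=\frac{\omega^2(x-1)}{1-\omega x}=1-a(x).$$
This is the standard Temperley–Lieb $R$-matrix, since $b/a=\sin u/\sin(\pi/3-u)$ for $x=e^{2iu}$. It is regular at $0$ and $\infty$, and satisfies
$$R_i(x)R_i(1/x)=1,\qquad e_iR_i(x)=e_i,$$
$$R_1(y/x)R_2(y)R_1(x)=R_2(x)R_1(y)R_2(y/x).$$

Let $T_L(z)$ add a row in which tile $j$ has weight $a(e^{i\pi/3}z_j)$ for type A and $b(e^{i\pi/3}z_j)$ for type B. Both $T_L$ and $R_i$ preserve the sum of the coordinates.

At $z=\mathbf 1=(1,\dots,1)$ all tile weights are $1/2$. The row BABA… sends every pattern to the same pattern, so $T_L(\mathbf1)$ has a unique stationary distribution. By Cramer's rule, the fixed space of $T_L(z)$ is generically one-dimensional. It is spanned by a rational vector $p(z)$ with coordinate sum one. This vector is regular at $\mathbf1$, and $p(\mathbf1)$ is the law of the half-cylinder pattern.

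Let $\sigma_i$ exchange $z_i$ and $z_{i+1}$. The Yang–Baxter equation gives
$$R_i(z_{i+1}/z_i)T_L(z)=T_L(\sigma_iz)R_i(z_{i+1}/z_i).$$
By uniqueness,
$$R_i(z_{i+1}/z_i)\,p(z)=p(\sigma_iz).\tag{1}$$
Likewise, $p$ is covariant under simultaneous rotation of patterns and variables.

**Lemma 4.** There is a symmetric polynomial $Z_L$, with $Z_L(\mathbf1)\ne0$, such that $\Psi_L=Z_Lp$ is polynomial of degree at most $L-1$ in each variable, and
$$(\Psi_L)_{\alpha_0}=\Delta:=\prod_{i<j}[z_i,z_j].$$

*Proof.* Equation (1) says that $(e_ip)_\alpha=\delta_ip_\alpha$, where
$$\delta_if=\omega\,\frac{(z_i-\omega z_{i+1})\sigma_if-(z_{i+1}-\omega z_i)f}{z_{i+1}-z_i}.$$
The operator $\delta_i$ commutes with multiplication by symmetric functions. It preserves the space $\mathcal P$ of polynomials of degree at most $L-1$ in each variable.

If $\alpha$ lacks the arc $(i,i+1)$, then $\delta_ip_\alpha=0$. This applies to $\alpha_0$ for all $1\le i<L$, so $S=p_{\alpha_0}/\Delta$ is symmetric. We show that $p_\beta\in S\mathcal P$ for all $\beta$, by downward induction on the total arc length per period, $|\beta|$.

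For rotations of $\alpha_0$ this follows from covariance. Any other $\beta$ has adjacent arcs $(a,i)$ and $(i+1,b)$ that are not translates of each other by $L$. Then $\alpha=e_i\beta$ has the arc $(i,i+1)$ immediately inside $(a,b)$, and $|\alpha|=|\beta|+2$.

The preimages of $\alpha$ under $e_i$ are $\alpha$, $\beta$, and the patterns $\gamma$ obtained by reconnecting $(i,i+1)$ with another arc immediately inside $(a,b)$. Such a reconnection replaces two side-by-side arcs by two nested arcs, so $|\gamma|>|\alpha|$. Hence
$$p_\beta=\delta_ip_\alpha-p_\alpha-\sum_\gamma p_\gamma\in S\mathcal P.$$

Since $p\neq0$, we have $S\ne0$. Put $\Psi_L=p/S$. Its coordinate sum $Z_L=1/S$ is a polynomial. Finally, $Z_L(\mathbf1)\,p_{\alpha_0}(\mathbf1)=\Delta(\mathbf1)\ne0$. ∎

We set $\Psi_0=\Psi_1=1$. For $w=(w_1,\dots,w_{L-2})$ write
$$W=\prod_jw_j,\qquad \kappa(u,v;w)=[v,u]\prod_j[v,w_j][w_j,u].$$
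Since $[1/x,1/y]=[y,x]/(xy)$,
$$\kappa(1/v,1/u;1/w)=\frac{\kappa(u,v;w)}{(uv)^{L-1}W^2}.\tag{2}$$

**Lemma 5.** If $v=\omega^2u$, then
$$\Psi_L(v,w,u)=\kappa(u,v;w)\,\varphi_0\Psi_{L-2}(w),\qquad \Psi_L(u,v,w)=\kappa(u,v;w)\,\varphi_1\Psi_{L-2}(w).$$

*Proof.* The two statements are equivalent by rotation. The equation $\delta_1\Psi_\alpha=0$ shows that the components of $\Psi_L(u,v,w)$ without the arc $(1,2)$ vanish. So this vector lies in the image of $\varphi_1$.

Place two tiles, with arguments $x$ and $\omega^2x$, above the arc $(1,2)$. The choice BA reproduces this arc and lets the horizontal strand pass through. Its weight is $b(x)a(\omega^2x)=1$. The other three choices all give the same connectivity, and their total weight is $1-1=0$. Thus
$$T_L(u,v,w)\varphi_1=\varphi_1T_{L-2}(w).$$

By uniqueness of the fixed vector, $\Psi_L(u,v,w)$ is a scalar multiple of $\varphi_1\Psi_{L-2}(w)$. Rotating and comparing the $\alpha_0$ components shows that the scalar is $\kappa$. ∎

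## 3. An inhomogeneous determinant

Glue the reflection of a pattern $\alpha$ above a pattern $\beta$. Let $N(\alpha,\beta)$ be the number of contractible loops surrounding $o$. Define a bilinear form on $V_L$ by $\langle\alpha,\beta\rangle=n^{N(\alpha,\beta)}$.

The operators $e_1,\dots,e_{L-1}$ are self-adjoint for this form, because they can be slid across height zero without meeting $o$. Also,
$$\langle\varphi_1\alpha,\varphi_1\beta\rangle=\langle\alpha,\beta\rangle,\qquad \langle\varphi_0\alpha,\varphi_0\beta\rangle=n\langle\alpha,\beta\rangle.\tag{3}$$
Put $F_L(z)=\langle\Psi_L(1/z),\Psi_L(z)\rangle$. The two half-cylinders are independent, so
$$F_L(\mathbf1)=Z_L(\mathbf1)^2\,\mathbb E[n^{N_L}].\tag{4}$$

Write $s=e^{i\theta/2}$ and $n=2\cos\theta$, so that $(s+s^{-1})^2=n+2$. Define
$$h(x,y)=\frac{[x,y][y,x]}{xy}=\frac{x^2+xy+y^2}{xy},\qquad d(x,y)=\frac{(x-y)^2}{xy},$$
$$K(x,y)=\sqrt3\left(\frac{s}{[x,y]}+\frac{s^{-1}}{[y,x]}\right),$$
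$$\mathcal D_L(z)=\prod_{i<j}\frac{h(z_i,z_j)^2}{d(z_i,z_j)}\ \det\big[z_iK(z_i,z_j)\big]_{i,j=1}^L .$$

**Proposition 6.** We have $\mathcal D_L=(s+s^{-1})^{\epsilon}F_L$, where $\epsilon\in\{0,1\}$ is the parity of $L$.

*Proof.* The cases $L=0,1$ are immediate. For $L\ge2$ we show that both $X=F$ and $X=\mathcal D$ have the following properties.

**(a)** $X_L$ is a symmetric Laurent polynomial, with exponents in $[-(L-1),L-1]$ in each variable.

**(b)** If $v=\omega^2u$, then
$$X_L(u,v,w)=3\prod_j\frac{(w_j-\omega u)^4}{uvw_j^2}\;X_{L-2}(w).$$

**(c)** As $u\to0$,
$$\big[(uv)^{L-1}X_L(u,v,w)\big]_{v=0}=(n+2)\,u^2W^2X_{L-2}(w)+O(u^3).$$

These properties suffice. By induction, (a) and (b), the difference $\mathcal D_L-(s+s^{-1})^\epsilon F_L$ is divisible by $H_L=\prod_{i<j}h(z_i,z_j)$. The extreme exponents of $H_L$ in each variable are $\pm(L-1)$, so the quotient is independent of $z$. Since
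$$\big[(uv)^{L-1}H_L(u,v,w)\big]_{v=0}=u^2W^2H_{L-2}(w)+O(u^3),$$
property (c) forces the quotient to vanish.

*The properties of $\mathcal D$.* The determinant is symmetric and vanishes when $z_i=z_j$, so it vanishes there to second order. Its poles along $[z_i,z_j]=0$ have order at most two. Thus $\mathcal D_L$ is a Laurent polynomial. The matrix entries stay bounded when one variable tends to $0$ or $\infty$, which gives (a).

At $v=\omega^2u$, only the terms containing both entries $(1,2)$ and $(2,1)$ survive. Their double pole is $-3uv/[u,v]^2$ times the determinant in $w$. At this point
$$[v,u]^2=3uv,\qquad d(u,v)=-3,\qquad \frac{h(u,w_j)^2h(v,w_j)^2}{d(u,w_j)d(v,w_j)}=\frac{(w_j-\omega u)^4}{uvw_j^2}.$$
This gives (b).

When $z_i\to0$, the off-diagonal entries of row $i$ vanish, and the diagonal entry is $s+s^{-1}$. Hence
$$z_i^{L-1}\mathcal D_L\to(s+s^{-1})\Big(\prod_{j\ne i}z_j\Big)\mathcal D_{L-1}.$$
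Applying this twice gives (c).

*Properties (a) and (b) for $F$.* Symmetry follows from (1), self-adjointness and $R_i(x)R_i(1/x)=1$. The degree bound follows from Lemma 4.

Since $e_1R_1=e_1$, the vector $e_1\Psi_L$ is symmetric in its first two variables. For $v=\omega^2u$, Lemma 5 shows that $\Psi_L(u,v,w)$ is fixed by $e_1$. Therefore
$$F_L(u,v,w)=\langle\Psi_L(1/v,1/u,1/w),\Psi_L(u,v,w)\rangle.$$
Lemma 5 applies to both factors. With (2) and (3), it gives
$$(uv)^{L-1}F_L(u,v,w)=W^{-2}\kappa(u,v;w)^2F_{L-2}(w).\tag{5}$$
This is (b), because $[v,w_j]^2[w_j,u]^2=(w_j-\omega u)^4$.

*Property (c) for $F$.* Fix generic $w$. Consider the following vector-valued polynomials in $(u,v)$:
$$\Xi=W^{-2}\Psi_L(v,w,u),\qquad \Xi^*=(uv)^{L-1}\Psi_L(1/v,1/w,1/u).$$
Their constant and linear terms are determined by their restrictions to the two lines $[u,v]=0$ and $[v,u]=0$. Define
$$Y_0=\varphi_0\Psi_{L-2}(w),\qquad Y_1=R_{L-1}(\infty)\cdots R_2(\infty)\,\varphi_1\Psi_{L-2}(w),$$
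$$Y_0^*=\varphi_0\Psi_{L-2}(1/w),\qquad Y_1^*=R_{L-1}(0)\cdots R_2(0)\,\varphi_1\Psi_{L-2}(1/w).$$

On the line $[u,v]=0$, Lemma 5 gives $\Xi=[v,u]Y_0+O(u^2)$. On the line $[v,u]=0$, use (1) to write
$$\Psi_L(v,w,u)=R_{L-1}(w_{L-2}/u)\cdots R_2(w_1/u)\,\Psi_L(v,u,w).$$
Lemma 5 then gives $\Xi=[u,v]Y_1+O(u^2)$. The same argument, with (2), applies to $\Xi^*$ with the roles of the two lines exchanged. Thus, up to terms of degree at least two,
$$\Xi=[v,u]Y_0+[u,v]Y_1,\qquad \Xi^*=[u,v]Y_0^*+[v,u]Y_1^*.$$

Up to terms of degree at least three, $W^{-2}(uv)^{L-1}F_L=\langle\Xi^*,\Xi\rangle$ therefore equals
$$[u,v][v,u]\big(\langle Y_0^*,Y_0\rangle+\langle Y_1^*,Y_1\rangle\big)+[u,v]^2\langle Y_0^*,Y_1\rangle+[v,u]^2\langle Y_1^*,Y_0\rangle.$$
We evaluate the four pairings.

- By (3), $\langle Y_0^*,Y_0\rangle=nF_{L-2}$.
- By self-adjointness, $R_i(0)R_i(\infty)=1$ and (3), $\langle Y_1^*,Y_1\rangle=F_{L-2}$.
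- Restricting to $[u,v]=0$ and comparing with (5) gives $\langle Y_1^*,Y_0\rangle=F_{L-2}$.
- Symmetry of $F_L$ in $u,v$ then gives $\langle Y_0^*,Y_1\rangle=F_{L-2}$.

At $v=0$ we have $[u,v][v,u]=u^2$ and $[u,v]^2+[v,u]^2=u^2$. This proves (c). ∎

## 4. The homogeneous limit: proof of Theorem 1

For an analytic kernel $k$, consider
$$\frac{\det[k(x_i,y_j)]}{\prod_{i<j}(x_j-x_i)(y_j-y_i)}.$$
As the points coalesce, this tends to the determinant of the first $L\times L$ Taylor coefficients of $k$.

We use a Möbius substitution, in the spirit of [BDZ]:
$$z=\frac{1+\omega^2x}{1+\omega x},\qquad z'=\frac{1+\omega y}{1+\omega^2y}.$$
Direct expansion gives
$$K(z,z')=(1+\omega x)(1+\omega^2y)\left(\frac{s}{1-xy}+\frac{s^{-1}}{1-x-y}\right).$$
The last factor has Taylor coefficients $s\delta_{jk}+s^{-1}\binom{j+k}{j}$. At the origin the two prefactors equal one, and $(dz/dx)(dz'/dy)=3$. Since $h(1,1)^2=9$,
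$$\mathcal D_L(\mathbf1)=3^{L(L-1)/2}D(L,\theta).\tag{6}$$
Combine (4), Proposition 6 and (6), and divide by the same identity at $\theta=\pi/3$, where $n=1$. This proves Theorem 1. ∎

A second substitution gives a Hankel determinant. From $\int e^{i\xi x}\operatorname{sech}(\pi x)\,dx=\operatorname{sech}(\xi/2)$ we get
$$e^{(\xi+\xi')/2}K(e^\xi,e^{\xi'})=\sqrt3\int_{\mathbb R}e^{i(\xi-\xi')x}\,\frac{\cosh(\pi x/3-i\theta/2)}{\cosh\pi x}\,dx.$$
Taking Taylor coefficients yields
$$D(L,\theta)=c_L\det_{0\le j,k<L}\left[\int_{\mathbb R}x^{j+k}\,\frac{\cosh(\pi x/3-i\theta/2)}{\cosh\pi x}\,dx\right],\tag{7}$$
where $c_L\neq0$ does not depend on $\theta$.

## 5. A Szegő theorem

The orthonormal polynomials for $dx/\cosh\pi x$ are the classical Meixner–Pollaczek polynomials, given by
$$Q_0=1,\qquad (k+1)Q_{k+1}=2xQ_k-kQ_{k-1}.$$
Put $u_k=Q_k/\sqrt{\cosh\pi x}$. Let $P=P_L$ be the orthogonal projection of $L^2(\mathbb R)$ onto the span of $u_0,\dots,u_{L-1}$. By the Christoffel–Darboux formula its kernel is
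$$P(x,y)=\frac L2\,\frac{u_L(x)u_{L-1}(y)-u_{L-1}(x)u_L(y)}{x-y}.\tag{8}$$

Functions act by multiplication, and determinants are taken on the range of $P$. Write $\hat f(\xi)=\int f(x)e^{-i\xi x}dx$ and $\psi=\Gamma'/\Gamma$.

**Proposition 7.** Let $f:\mathbb R\to\mathbb C$ be smooth, with $f$ and each of its derivatives $O(e^{-\pi|x|})$. Then
$$\det(Pe^fP)\sim\exp\left(\frac1\pi\int f(x)\big(\log2L-\operatorname{Re}\psi(\tfrac12+ix)\big)dx+J(f)\right),$$
where
$$J(f)=\frac1{4\pi^2}\int_0^\infty\xi\,\hat f(\xi)\hat f(-\xi)\,d\xi.$$

The proof follows Widom's operator approach to Szegő theorems [W]. We first estimate the kernel. Put
$$\Phi(x)=x\log2L-\arg\Gamma(\tfrac12+ix),\qquad\text{so that}\qquad \Phi'(x)=\log2L-\operatorname{Re}\psi(\tfrac12+ix).$$

**Lemma 8.** For $L\ge2$, $k\in\{L-1,L\}$ and $R\ge1$,
$$\int_{-R}^RLu_k^2\,dx\le CR.\tag{9}$$
Moreover, for all real $x$,
$$\sqrt{\pi L/2}\;u_k(x)=\cos\big(\Phi(x)-k\pi/2\big)+\varepsilon_k(x),\qquad |\varepsilon_k|+|\varepsilon_k'|\le Ce^{|x|/2}\,\frac{\log L}{L}.\tag{10}$$

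*Proof.* Let $h_k(v)=\tanh^kv\,\operatorname{sech}v$. Then
$$u_k(x)=\frac{i^k}{\pi}\sqrt{\cosh\pi x}\;I_k(x),\qquad I_k(x)=\int_{\mathbb R}h_k(v)e^{-2ixv}dv.$$
Indeed, this holds for $k=0$, and the identity $h_k'=kh_{k-1}-(k+1)h_{k+1}$ gives the recurrence.

Take $\operatorname{Re}v\ge0$ and $|\operatorname{Im}v|\le\eta<\pi/4$. Put $\zeta=e^{-2v}$ and $c=\cos2\eta$. Then $|\zeta|\le1$ and $\operatorname{Re}\zeta\ge c|\zeta|$, so
$$|\tanh v|^2=\left|\frac{1-\zeta}{1+\zeta}\right|^2\le e^{-c|\zeta|},\qquad |h_k(v)|^2\le4|\zeta|e^{-ck|\zeta|}.$$
Parity gives the corresponding bounds for $\operatorname{Re}v\le0$. Shift the contour to $\operatorname{Im}v=-\eta$ and apply Plancherel's theorem:
$$\int|I_k(x)|^2e^{4\eta x}dx\le\frac{4\pi}{ck}.$$
Choose $\pi-4\eta=1/R$, so that $c=\sin(1/(2R))$. Since $u_k^2$ is even, (9) follows.

For (10), fix $\eta$ by $\pi/2-2\eta=1/2$. Define
$$m(v)=2e^{-v}\exp(-2Le^{-2v}),\qquad \rho(v)=h_k(v)-m(v)-(-1)^km(-v).$$
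In the half-strip above, $|\tanh v-e^{-2\zeta}|\le C|\zeta|^2$. Telescoping the $k$-th powers gives
$$|h_k(v)-m(v)|\le C|\zeta|^{1/2}\big(|\zeta|+L|\zeta|^2\big)e^{-c_1L|\zeta|}\le C|\zeta|^{3/2}e^{-c_2L|\zeta|},$$
with $c_1,c_2>0$. The term $|m(-v)|\le2|\zeta|^{-1/2}e^{-2cL/|\zeta|}$ satisfies a bound of the same form. By parity,
$$\int_{\operatorname{Im}v=\pm\eta}(1+|v|)\,|\rho(v)|\,|dv|\le CL^{-3/2}\log L.$$
Shifting to $\operatorname{Im}v=-\eta\operatorname{sgn}x$, we see that $\int\rho(v)e^{-2ixv}dv$ and its $x$-derivative are $O(e^{-2\eta|x|}L^{-3/2}\log L)$. Finally,
$$\int m(v)e^{-2ixv}dv=(2L)^{-1/2-ix}\,\Gamma(\tfrac12+ix),\qquad |\Gamma(\tfrac12+ix)|^2=\frac{\pi}{\cosh\pi x}.$$
These give (10). ∎

*Proof of Proposition 7.*

**Step 1: the kernel.** Insert (10) into (8), and use $|\Phi'(x)|\le C(\log L+\log(2+|x|))$. On the diagonal this gives
$$P(x,x)=\frac{\Phi'(x)}\pi+O\big(e^{2|x|}L^{-1}\log^2L\big).$$
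Hence
$$\operatorname{Tr}(PfP)=\frac1\pi\int f\,\Phi'+o(1).\tag{11}$$
The mean value theorem, applied to the error in the numerator of (8), also gives
$$P(x,y)-\frac{\sin(\Phi(x)-\Phi(y))}{\pi(x-y)}\longrightarrow0\quad\text{uniformly on compact sets.}\tag{12}$$

**Step 2: two strong limits.** Let $\Pi_+$ and $\Pi_-$ be the projections onto positive and negative frequencies. Let $U_\pm$ be multiplication by $e^{\mp i\Phi}$. The sine kernel in (12) is the kernel of
$$\widetilde P=U_+\Pi_+U_+^*+U_-\Pi_-U_-^*-1.$$
Up to a multiplier independent of $L$, $U_\pm^2$ translates frequencies by $\mp2\log2L$. So $U_\pm^2\to0$ weakly, and $U_\pm^*\widetilde PU_\pm\to\Pi_\pm$ strongly.

By (12), tested against compactly supported functions, $U_\pm^*PU_\pm\to\Pi_\pm$ weakly. Weak convergence of orthogonal projections to an orthogonal projection is strong. Thus
$$U_\pm^*PU_\pm\to\Pi_\pm\quad\text{strongly.}\tag{13}$$

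**Step 3: commutators.** In the rest of this proof, brackets denote commutators. For a Schwartz function $g$,
$$\left|\frac{g(x)-g(y)}{x-y}\right|\le\frac{C}{(1+|x|)(1+|y|)}.$$
Put $\nu=L(u_L^2+u_{L-1}^2)$. By (8), the squared modulus of the kernel of $[P,g]$ is at most
$$\frac{C\,\nu(x)\nu(y)}{(1+x^2)(1+y^2)}.$$
By (9) and dyadic summation, its integral is bounded, and its integral outside $[-R,R]^2$ is $O(1/R)$, uniformly in $L$. The same holds for $[\widetilde P,g]$. With (12), we obtain
$$[P,g]=\sum_\pm U_\pm[\Pi_\pm,g]U_\pm^*+o(1)\quad\text{in Hilbert–Schmidt norm.}\tag{14}$$
This also applies when $g-1$ is Schwartz.

**Step 4: a normal family.** For $t\in\mathbb C$ put $g=e^{tf}$ and
$$E_L(t)=\det(PgP)\,e^{-t\operatorname{Tr}PfP}=\det\big(PgP\,e^{-tPfP}\big).$$
The $t$-derivative of the last operator is
$$Pg(1-P)fP\,e^{-tPfP}=-P[P,g][P,f]P\,e^{-tPfP}.$$
By Step 3, its trace norm is bounded uniformly in $L$ and locally uniformly in $t$. Since $|\det(1+M)|\le e^{\|M\|_1}$, the entire functions $E_L$ are locally uniformly bounded. By Vitali's theorem, it suffices to find their limit for small $t$.

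**Step 5: the limit.** Suppose $\|g-1\|_\infty\le1/2$. The inverse of $PgP$ on the range of $P$ is $B_L=\sum_{j\ge0}(P(1-g))^jP$, and
$$E_L'/E_L=-\operatorname{Tr}\big(B_L[P,g][P,f]\big).$$
Substitute (14). The cross terms tend to zero in trace norm, since each contains a weakly null unitary $U_\pm^2$ between two fixed Hilbert–Schmidt operators. For the other two terms, apply (13) to the series for $B_L$. Writing $\mathcal W_\pm(g)=\Pi_\pm g\Pi_\pm$ on the range of $\Pi_\pm$, we find
$$E_L'/E_L\longrightarrow\sum_\pm\operatorname{Tr}\big(\mathcal W_\pm(g)^{-1}\mathcal W_\pm(gf)-\mathcal W_\pm(f)\big).\tag{15}$$

Consider the $+$ term. The functions $f_\pm=\Pi_\pm f$ are bounded, and multiplication by $f_\pm$ preserves the range of $\Pi_\pm$. With $X=\mathcal W_+(f_-)$ and $Y=\mathcal W_+(f_+)$, it follows that
$$\mathcal W_+(g)=e^{tX}e^{tY},\qquad \mathcal W_+(gf)=e^{tX}(X+Y)e^{tY}.$$
The operator in (15) is therefore
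$$e^{-tY}Xe^{tY}-X=\int_0^te^{-rY}[X,Y]e^{rY}dr.$$
Here $[X,Y]=\Pi_+f\,\Pi_-f\,\Pi_+$ is trace class. In Fourier variables its trace is
$$\frac1{4\pi^2}\int_{a>0}\int_{b<0}\hat f(a-b)\hat f(b-a)\,db\,da=J(f).$$
So the $+$ term equals $tJ(f)$. By reflection, so does the $-$ term.

Since $E_L(0)=1$, we get $E_L(t)\to e^{t^2J(f)}$, first for small $t$ and then for all $t$. Take $t=1$ and use (11). ∎

## 6. Proof of Theorem 2

Put $\lambda=3\theta/4$, and first assume $|\operatorname{Re}\lambda|<\pi/2$. In (7), move the contour to $x=3y/2-i\lambda/\pi$ with $y\in\mathbb R$. No pole is crossed. Translating the monomials does not change a Hankel determinant, so
$$D(L,\theta)=c_L'\det(Pe^fP),\qquad e^{f(y)}=\frac{2\cosh(\pi y)\cosh(\pi y/2-i\lambda)}{\cosh(3\pi y/2-i\lambda)},\tag{16}$$
with $c_L'$ independent of $\theta$.

Each hyperbolic cosine here has positive real part, and we define $f$ using their principal logarithms. The shift was chosen so that the phases cancel at both ends of the line. Consequently $f$ and its derivatives are $O(e^{-\pi|y|})$, locally uniformly in $\theta$, and Proposition 7 applies.

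To compute $\hat f$, differentiate twice and use
$$\int a^2\operatorname{sech}^2(ay-i\lambda)\,e^{-i\xi y}dy=\frac{\pi\xi\,e^{\lambda\xi/a}}{\sinh(\pi\xi/(2a))}.$$
The result is
$$\hat f(\pm\xi)=\frac\pi\xi(A_\pm-B),\qquad A_\pm=\frac{e^{\pm\tau\xi}}{\sinh(\xi/3)}-\frac{e^{\pm3\tau\xi}}{\sinh\xi},\qquad B=\frac1{\sinh(\xi/2)}.\tag{17}$$
Expanding at $\xi=0$ gives
$$\chi:=\hat f(0)/\pi=\tfrac7{36}-3\tau^2.$$

At $\theta=2\pi/3$, the pole of the weight in (7) at $x=-i/2$ is cancelled by its numerator. So (16) still holds, with $e^f=2\cosh(\pi y)/(1+2\cosh\pi y)$, and Proposition 7 still applies. Formula (17) extends to this case by dominated convergence as real $\theta\uparrow2\pi/3$.

Now insert Gauss's formula
$$\operatorname{Re}\psi(\tfrac12+ix)=\int_0^\infty\left(\frac{e^{-\xi}}\xi-\frac{\cos x\xi}{2\sinh(\xi/2)}\right)d\xi$$
and $\log2=\int_0^\infty(e^{-\xi}-e^{-2\xi})\,d\xi/\xi$ into Proposition 7. The linear and quadratic terms combine through
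$$B(A_++A_--2B)+(A_+-B)(A_--B)=A_+A_--B^2.$$
We obtain
$$\det(Pe^fP)\sim L^\chi e^{I(\tau)},\qquad I(\tau)=\int_0^\infty\left(\frac{A_+A_--B^2}4-\chi e^{-2\xi}\right)\frac{d\xi}\xi.$$

The only $\tau$-dependent term of $A_+A_-$ is $-2\cosh(2\tau\xi)/(\sinh(\xi/3)\sinh\xi)$. With $t=2\xi$,
$$I(\tau)-I(0)=-\int_0^\infty\left(\frac{\cosh\tau t-1}{2\sinh(t/6)\sinh(t/2)}-3\tau^2e^{-t}\right)\frac{dt}t.$$
We use the elementary identity
$$\frac{\cosh\tau t}{\sinh(t/6)}=\frac1{\sinh(t/2)}\sum_{j=-1}^1\cosh\big((\tau+j/3)t\big)$$
and the classical formula
$$\log\big(G(1+a)G(1-a)\big)=-\int_0^\infty\left(\frac{\cosh at-1}{2\sinh^2(t/2)}-a^2e^{-t}\right)\frac{dt}t,\qquad|\operatorname{Re}a|<1.$$
(Both sides of the latter have Taylor series $-(1+\gamma)a^2-\sum_{k\ge2}\zeta(2k-1)a^{2k}/k$, where $\gamma$ is Euler's constant.) Together they give
$$e^{I(\tau)-I(0)}=\mathcal A(\tau)/\mathcal A(0).$$

Dividing by the case $\tau=1/6$ proves the stated limit. The bounds in Steps 1 and 4 are locally uniform in $\theta$, so Vitali's theorem gives locally uniform convergence in the open strip. ∎

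## 7. Proof of Theorem 3

**Cylinder probabilities.** Let $L$ be even. All clusters on the cylinder are almost surely finite. If the cluster of $o$ wraps, no contractible loop surrounds $o$, because loops do not cross open edges. If it does not wrap, its outer boundary is such a loop. So the wrapping event is $\{N_L=0\}$. Theorems 1 and 2 at $\theta=\pi/2$ give its asymptotics, since $1/12-3/16=-5/48$.

The next observation is from [MN2]. Let $N_L'$ count the contractible loops surrounding $o'$, and let $\ell$ be the loop passing between $o$ and $o'$. If $\ell$ is contractible, then $|N_L-N_L'|=1$. Otherwise $N_L=N_L'=0$. Since $N_L$ and $N_L'$ have the same law,
$$\mathbb P(\ell\text{ is noncontractible})=\mathbb P(N_L=N_L'=0)=\mathbb E[(-1)^{N_L}].$$
Theorems 1 and 2 at $\theta=2\pi/3$ give the second asymptotic formula.

**Standard tools.** To pass to the plane, we use three facts about critical bond percolation.

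1. *Harris's inequality* [G]: increasing events are positively correlated.
2. *Russo–Seymour–Welsh (RSW) estimates* [G]: crossings of rectangles and circuits in annuli of a fixed shape have probability bounded below, uniformly in the scale.
3. *Arm separation and extension* [K; N, §4]: conditionally on the two-arm event in $\Lambda_r$, the arms are well separated and land on prescribed disjoint macroscopic boundary intervals with probability bounded below. Such arms can be joined to open and dual-open RSW crossings, placed in disjoint regions of fixed shape, at the cost of a constant factor.

Take $L=8r$ with $r$ large, so that $\Lambda_{2r}$ embeds in the cylinder.

**One arm.** A wrapping cluster of $o$ reaches $\partial\Lambda_{2r}$. Hence $\mathbb P(N_L=0)\le\pi_1(2r)$.

For the converse, consider three increasing events:

- $o$ is joined to $\partial\Lambda_{2r}$;
- an open circuit in $\Lambda_{2r}\setminus\Lambda_r$ surrounds $\Lambda_r$;
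- the band $|y|\le r$ contains an open noncontractible cycle.

The second has probability bounded below by RSW. So does the third, since it is implied by horizontal crossings of $[2jr,(2j+4)r]\times[-r,r]$ and vertical crossings of $[2jr,(2j+2)r]\times[-r,r]$ for $j=0,1,2,3$.

When all three occur, the circuit meets both the arm and the cycle, so the cluster of $o$ wraps. Harris's inequality gives $\mathbb P(N_L=0)\ge c\,\pi_1(2r)$. By monotonicity, $\pi_1(r)\asymp r^{-5/48}$.

**Two arms.** The event $\{N_L=N_L'=0\}$ says that the cluster of $o$ and the dual cluster of $o'$ both wrap. Its probability is therefore at most $\pi_2(r)$.

For the converse, use fact 3 to land the open arm on the middle third of the top side of $\Lambda_r$, and the dual arm on the middle third of the bottom side. Extend them to heights $3r$ and $-3r$. By the construction above, add an open noncontractible cycle in the band $2r\le y\le3r$ and a dual-open one in $-3r\le y\le-2r$. The open and dual constructions occupy disjoint regions, so the total cost is a constant factor. Both clusters now wrap. Thus
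$$\pi_2(r)\asymp\mathbb P(N_L=N_L'=0)\asymp r^{-1/4}.$$

**Two-point function.** Take $r=\lfloor|x|/10\rfloor$. Independence in disjoint boxes gives $\mathbb P(o\leftrightarrow x)\le\pi_1(2r)^2$. Conversely, two such arms are joined by circuits in $\Lambda_{2r}\setminus\Lambda_r$ and in its translate by $x$, together with a crossing between the two inner boxes. By RSW and Harris's inequality, this costs a constant factor. Hence
$$\mathbb P(o\leftrightarrow x)\asymp\pi_1(2r)^2\asymp|x|^{-5/24}.\qquad∎$$
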